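\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\def\reg{\operatorname{reg}}
\def\indeg{\operatorname{indeg}}
\def\tor{\operatorname{Tor}}
\def\pd{\operatorname{pd}}
\def\dept{\operatorname{depth}}
\def\ind{\operatorname{ind}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbf P}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\ip{{\mathfrak p}}
\def\ra{\rightarrow}

\begin{document}
\title[Regularity of prime ideals]{Castelnuovo-Mumford regularity of prime ideals and a conjecture of Bayer and Mumford}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Homogeneous prime ideals in $n$ variables are constructed that are generated in degrees at most $d$ and have Castelnuovo-Mumford regularity at least $d^{2^{cn}}$. Here $c>0$ is an absolute constant, and $d$ and $n$ are arbitrary beyond absolute thresholds. This disproves the singly exponential bound conjectured by Bayer and Mumford. Doubly exponential growth is also shown to occur for projectively normal varieties of codimension two, so that the Eisenbud-Goto inequality fails for projectively normal varieties. The results hold in every characteristic.
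\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a homogeneous prime ideal, generated in degrees at most $d$, in a polynomial ring $R$ with $n$ variables over a field $k$. This paper is about how large the Castelnuovo-Mumford regularity of $P$ can be in terms of $d$ and $n$.

Every ideal generated in degrees at most $d$ has regularity at most $(2d)^{2^{n-2}}$ (see \cite{CS}), and the highly non-reduced ideals of Mayr and Meyer show that a double exponential is needed (see \cite{MM,BS}). For the ideal of a smooth complex variety, on the other hand, the regularity is at most $nd$ by \cite{BEL}, and similar bounds hold under mild singularities \cite{CU}. In 1993 Bayer and Mumford singled out reduced equidimensional ideals as the missing case, and conjectured that they satisfy a singly exponential bound $d^{O(n)}$ (see the comments after Theorem 3.12 in \cite{BM}, and the survey \cite{MP2}). We show that this is false, and that prime ideals behave essentially as badly as arbitrary ones. If $k$ is infinite, then for all $d\geq d_0$ and $n\geq n_0$ there is a prime $P$ as above with
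$$
\reg (P)\geq d^{2^{cn}},
$$
where $d_0$, $n_0$ and $c>0$ are absolute constants, see Theorem \ref{Main}.

A second result shows that normality does not help. For $n=4r\geq 12$ and any $t\geq 2$, Theorem \ref{Normal} gives a prime $P$ of height two, generated in degrees at most $32^nt^3$, such that $R/P$ is normal and
$$
\reg (P)\geq t^{2^{r-1}}-n.
$$
In height two one has $\deg (R/P)\leq d^2$. Hence there is no bound of the form $\deg (R/P)^{O(n)}$ either, and the inequality of Eisenbud and Goto \cite{EG} fails for projectively normal varieties in $\PP^{15}$. As far as we know, these are the first normal counterexamples to that inequality.

The closest earlier work is that of McCullough and Peeva \cite{MP}, who disproved the Eisenbud-Goto conjecture by attaching a prime ideal to any homogeneous ideal $I$. The first syzygies of $I$ become generators of this prime. When $I$ is a Mayr-Meyer ideal the prime has doubly exponential regularity, but it also has generators of doubly exponential degree, so the conjecture of Bayer and Mumford is not affected. Primes whose first syzygies exceed the generators in degree by an arbitrary amount were given in \cite{CCMPV}. Ullery \cite{Ul} constructed ideals whose resolution has a large jump at a prescribed step, at the cost of a number of variables that grows with the jump. What we need is a doubly exponential jump that takes place after the first syzygies, in few variables. Theorem \ref{Ideal} provides such a jump beyond any given step.

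Our starting point is the method by which Chardin, Ha and Hoa \cite{CHH} estimate Ext modules. They study a module through a complex, with known shifts, of which it is a homology module. They also truncate, so that Betti numbers are controlled by a few values of a Hilbert polynomial, and they bound Tor by means of the Koszul complex (see \cite[2.1, 2.4 and 3.4]{CHH}). We apply this to truncations of complexes that compute sheaf cohomology. In \cite{CHH} the passage from a complex to its homology costs a double exponential. We observe that if the homology has a gap of length $g$, then this cost is postponed until after step $g$ of the resolution.

Complexes with such gaps come from Mumford's index theorem: on a power of an abelian variety of dimension $g$, the line bundles we use have cohomology only in degrees divisible by $g$. The degree in which it sits is decided by an inequality between sums of unit fractions, and Sylvester's greedy expansion \cite{Sy} then produces the double exponential. Abelian varieties have been used before to obtain unexpected behavior of regularity, for instance in \cite{CEL}. Quadratic growth caused by curves of genus one appears in the work of H\`a and Trung \cite{HT} on symbolic powers. That positivity of a small symmetric matrix can force doubly exponential entries is familiar from Khachiyan's example in semidefinite programming. The two ways in which we pass from modules to prime ideals are known: Bourbaki sequences, as in \cite{EvG,Mi}, and the Rees-like algebras of \cite{MP}.

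Section \ref{A} contains the general estimates for complexes with a gap. In Section \ref{B} they are applied to line bundles on abelian varieties. Section \ref{C} treats normal varieties of codimension two. In Section \ref{D} we bring the degrees of the generators down to a constant and prove the main result (see Theorem \ref{Main} and Theorem \ref{Bounded}).

\section{General estimates on the syzygies of homology modules}\label{A}

Let $R$ be a standard graded polynomial ring over $k$, and let $x$ denote the sequence of its $n$ variables. For a finitely generated graded $R$-module $N$, set $\beta_j(N):=\dim_k\tor_j^R(N,k)$ and let $t_j(N)$ be the largest degree in which $\tor_j^R(N,k)$ is non-zero. Thus $\reg (N)=\max_j\{t_j(N)-j\}$.

Complexes are indexed homologically, with $H_j=H^{-j}$ and $C[g]_j=C_{j-g}$. For a bounded complex $C$ of graded $R$-modules, not necessarily finitely generated, $H_j(x;C)$ denotes the homology of the tensor product of $C$ with the Koszul complex on $x$. There is a spectral sequence
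\begin{equation}\label{ESS}
E^2_{p,q}=\tor_p^R(H_q(C),k)\Longrightarrow H_{p+q}(x;C).
\end{equation}

\begin{Lemma}\label{Gap}
Let $g\geq 1$. Assume that $H_j(C)=0$ for $j<0$ and for $0<j<g$. Then, for $j\leq g$, the graded vector space $\tor_j^R(H_0(C),k)$ is a quotient of $H_j(x;C)$.
\end{Lemma}

\begin{proof}
In (\ref{ESS}) no non-zero differential arrives at position $(j,0)$. Those that leave it arrive at the positions $(j-s,s-1)$ with $s\geq 2$. Such a term vanishes unless $s-1\geq g$ and $j\geq s$, which forces $j>g$. So $E^2_{j,0}=E^\infty_{j,0}$ for $j\leq g$, and this is a quotient of $H_j(x;C)$.
\end{proof}

In the rest of this section the variables are divided into $q$ blocks, of sizes $n_1,\ldots ,n_q$. We grade $R$ by $\NN^q$, giving the variables of block $i$ the degree $e_i$, the $i$-th unit vector. The invariants $t_j$ and $\reg$ always refer to the total degree.

Let $W$ be a projective scheme over $k$. Let $\check C$ be an exact $k$-linear functor from coherent sheaves on $W$ to bounded complexes of vector spaces that computes sheaf cohomology, for instance the \v Cech complex of an affine cover. Write $h^*(\cF ):=\sum_j\dim_kH^j(W,\cF )$.

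\begin{Lemma}\label{Trunc}
Let $\cL_1,\ldots ,\cL_q$ be line bundles on $W$, and let the variables of block $i$ act through $n_i$ sections that generate $\cL_i$. For a coherent sheaf $\cF$ set $\cF (\mu ):=\cF\otimes\cL_1^{\mu_1}\otimes\cdots\otimes\cL_q^{\mu_q}$ and
$$
C:=\bigoplus_{\mu\in\NN^q}\check C(\cF (\mu )).
$$
Let $B$ be the set of $\mu\in\NN^q$ with $\mu_i<n_i$ for all $i$. Then, for any $j$,

(1) $H_j(x;C)_\mu =0$ for $\mu\notin B$,

(2) $\dim_kH_j(x;C)\leq 2^n\sum_{\mu\in B}h^*(\cF (\mu ))$.
\end{Lemma}

\begin{proof}
(1) Let $K$ be the tensor product of $C$ with the Koszul complex on block $i$. In a degree $\nu\in\NN^q$ with $\nu_i\geq n_i$, it is obtained by applying $\check C$ to the whole Koszul complex of sheaves
$$
0\ra \cF (\nu -n_ie_i)\ra\cdots\ra\cF (\nu -e_i)^{n_i}\ra\cF (\nu )\ra 0.
$$
This complex is exact, because the sections generate $\cL_i$. So $K$ is exact in all degrees whose $i$-th coordinate is at least $n_i$. The same remains true after tensoring with the Koszul complex on the other blocks, which does not affect this coordinate.

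(2) By (1) and (\ref{ESS}), the dimension is at most that of the part of $\bigwedge^\bullet k^n\otimes_kH_\bullet (C)$ with degrees in $B$. Only the components $H_\bullet (C)_\mu$ with $\mu\in B$ contribute to this part.
\end{proof}

Lower bounds for the regularity will be read off from the set of degrees in which a module is non-zero.

\begin{Lemma}\label{Lower}
Let $N$ be a finitely generated $\NN^q$-graded $R$-module. If $N_\mu\neq 0$ and $N_{\mu +se_q}=0$ for $s\gg 0$, then $\reg (N)\geq\mu_q$.
\end{Lemma}

\begin{proof}
Let $R'$ be the polynomial ring on the last block. For a multigraded module $M$, let $M'$ be the sum of the components whose first $q-1$ degrees are $\mu_1,\ldots ,\mu_{q-1}$. It is an $R'$-module, graded by the last degree. Let $F_\bullet$ be the minimal multigraded free resolution of $N$. The basis elements of $F_j$ have degrees in $\NN^q$ and total degrees at most $\reg (N)+j$. Hence $F'_\bullet$ is a free resolution of $N'$ in which $F'_j$ is generated in degrees at most $\reg (N)+j$. Thus $\reg (N')\leq\reg (N)$. But $N'$ has finite length and is non-zero in degree $\mu_q$.
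\end{proof}

\section{Estimates for modules attached to abelian varieties}\label{B}

Fix an elliptic curve $E$ over $k$, with origin $o$, and an integer $g\geq 1$. Set
$$
A:=E^g,\qquad \Theta :=\cO_E(o)^{\boxtimes g}.
$$
A linear form $v$ in $q$ variables with integer coefficients defines a homomorphism $v:A^q\ra A$. For a real quadratic form $H$, we write $\det H$ for the determinant of its symmetric matrix and $\ind H$ for the number of negative eigenvalues.

We recall two facts from \cite[Section 16]{Mu}, valid in any characteristic. Let $\cL$ be a line bundle on an abelian variety, and let $\phi_\cL$ be the associated homomorphism to the dual variety. Then $\chi (\cL )^2=\deg\phi_\cL$. If $\chi (\cL )\neq 0$, then $\cL$ has exactly one non-zero cohomology group. Its degree is the number of positive roots, counted with multiplicity, of the polynomial $s\mapsto\chi (\cL\otimes\mathcal M^s)$, where $\mathcal M$ is any ample line bundle.

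\begin{Lemma}\label{Index}
Let $v_\alpha$ be finitely many integral linear forms in $q$ variables and let $m_\alpha$ be integers. Set $H:=\sum_\alpha m_\alpha v_\alpha^2$ and assume that $\det H\neq 0$. Then the line bundle $\bigotimes_\alpha v_\alpha^*\Theta^{m_\alpha}$ on $A^q$ has cohomology only in degree $g\cdot\ind H$, and this cohomology has dimension $|\det H|^g$.
\end{Lemma}

\begin{proof}
On $A^q=(E^q)^g$ the line bundle is the $g$-th external power of the corresponding line bundle $\cL$ on $E^q$. By the K\"unneth formula we may assume that $g=1$. Identify $E^q$ with its dual by $\mathcal M:=\cO_E(o)^{\boxtimes q}$. Then $\phi_{\cL\otimes\mathcal M^s}$ is the endomorphism given by the integer matrix $H+s\,\mathrm{Id}$, whose degree is $\det (H+s\,\mathrm{Id})^2$. Therefore $\chi (\cL\otimes\mathcal M^s)=\det (H+s\,\mathrm{Id})$, both sides being positive for $s\gg 0$. The positive roots of this polynomial correspond to the negative eigenvalues of $H$.
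\end{proof}

The next lemma is one step of the greedy expansion into unit fractions.

\begin{Lemma}\label{Greedy}
Let $a\geq 1$ be an integer and let $0<\eta\leq 1$. There is an integer $m\geq 1$ such that
$$
0<\eta -\frac{1}{am+1}<a\eta^2.
$$
\end{Lemma}

\begin{proof}
Take the least $m$ for which $w:=1/(am+1)$ is smaller than $\eta$. Then $m\geq 1$ and $1/w-a\leq 1/\eta$. Hence $\eta -w=\eta w(1/w-1/\eta )\leq a\eta w<a\eta^2$.
\end{proof}

\begin{Theorem}\label{Module}
Let $g,r\geq 1$ and $t\geq 2$ be integers, and let $R$ have $n=(g+1)r$ variables. There is a finitely generated graded $R$-module $N$ with $\indeg (N)\geq 0$ such that

(1) $t_j(N)\leq gr$ for $j\leq g$,

(2) $\beta_j(N)\leq 2^n(g+1)^r\left[ 2tr(2g+1)^r\right]^g$ for $j\leq g$,

(3) $\reg (N)\geq t^{2^{r-1}}-1$.
\end{Theorem}

\begin{proof}
Let $s_0,s_1$ be a basis of $H^0(E,\cO_E(2o))$. The $g+1$ coefficients of the binary form $\prod_{l=1}^g(s_0(z_l)X+s_1(z_l)Y)$ are sections of $\Theta^2$ with no common zero. We use the setting of Lemma \ref{Trunc} with $W=A^r$, with $\cL_i$ the pullback of $\Theta^2$ from the $i$-th factor, with $n_i=g+1$, and with
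$$
\cF :=\Theta^{\boxtimes r}\otimes\sigma^*\Theta^{-2t},
$$
where $\sigma :A^r\ra A$ is the sum. Let $C$ be the resulting complex, shifted by $[g]$, and set
$$
N:=H_0(C)=\bigoplus_{\mu\in\NN^r}H^g(A^r,\cF (\mu )).
$$

The quadratic form of $\cF (\mu )$ is $H_\mu =\sum_i(2\mu_i+1)z_i^2-2t(\sum_iz_i)^2$, and
\begin{equation}\label{Edet}
\det H_\mu =\Big( 1-2t\sum_{i=1}^r\frac{1}{2\mu_i+1}\Big)\prod_{i=1}^r(2\mu_i+1).
\end{equation}
This is an odd integer, so it is not zero. As $H_\mu$ is positive definite on the hyperplane $\sum z_i=0$, its index is $0$ or $1$. By Lemma \ref{Index}, $C$ has homology only in degrees $0$ and $g$, and
\begin{equation}\label{Esupp}
N_\mu\neq 0\quad\Longleftrightarrow\quad\sum_{i=1}^r\frac{1}{2\mu_i+1}>\frac{1}{2t}.
\end{equation}
For $\mu\in B=\{0,\ldots ,g\}^r$, formula (\ref{Edet}) gives $|\det H_\mu |\leq 2tr(2g+1)^r$. Lemmas \ref{Gap} and \ref{Trunc} now show that $N$ is finitely generated and satisfies (1) and (2).

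To prove (3), set $\eta_1:=1/(2t)$. For $i=1,\ldots ,r-1$ choose $\mu_i$ by Lemma \ref{Greedy}, so that
$$
\eta_{i+1}:=\eta_i-\frac{1}{2\mu_i+1}\quad\text{satisfies}\quad 0<2\eta_{i+1}<(2\eta_i)^2.
$$
Then $1/\eta_r\geq 2t^{2^{r-1}}$. With these first coordinates, (\ref{Esupp}) says that $N_\mu\neq 0$ if and only if $2\mu_r+1<1/\eta_r$. This holds for $\mu_r=t^{2^{r-1}}-1$ and fails for $\mu_r\gg 0$. So (3) follows from Lemma \ref{Lower}.
\end{proof}

\section{Normal varieties of codimension two}\label{C}

In this section $k$ is infinite. It is known that Bourbaki sequences of sufficiently high syzygy modules yield prime ideals and normal domains (see \cite{EvG,Mi}). We need a graded version with a bound on the degrees, so we include a proof. The transversality argument follows Kleiman \cite{Kl}.

\begin{Proposition}\label{Bourbaki}
Let $n\geq 5$ and let $N$ be a finitely generated graded $R$-module with $\indeg (N)\geq 0$. Assume that $t_j(N)\leq e$ for $j\leq 3$ and that $\reg (N)>e$. Then there is a homogeneous prime ideal $P\subset R$ of height two such that

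(i) $R/P$ is normal,

(ii) $P$ is generated in degrees at most $(e+1)\beta_3(N)$,

(iii) $\reg (P)\geq\reg (N)-e+4$.
\end{Proposition}

\begin{proof}
Let $F_\bullet$ be the minimal free resolution of $N$, and let $Z\subset F_2$ be the image of $F_3$. It is generated in degrees at most $e$, and its rank $\rho$ is at most $\beta_3(N)$. The regularity of $N$ is attained at a step $j\geq 4$. Hence $\reg (Z)=\reg (N)+3$ and $Z$ is not free. As $Z$ is reflexive, $\rho\geq 2$. For a prime $\ip$ of height $h$ we have $\pd Z_\ip\leq\max\{h-3,0\}$. In particular $\tilde Z$ is locally free on an open set $U\subset\PP^{n-1}$ whose complement has codimension at least $4$.

Choose general elements $\varphi_1,\ldots ,\varphi_{\rho -1}$ of $Z_{e+1}$. Locally on $U$ they form a $\rho\times (\rho -1)$ matrix $\varphi$. We claim that the subscheme of $U$ defined by the maximal minors of $\varphi$ has codimension at least $2$, and is smooth outside a closed subset of codimension at least $6$ in $U$.

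Since the $k$-points of an affine space are dense, we may check this over the algebraic closure. As $Z_e$ generates $\tilde Z(e)$, the space $Z_{e+1}$ maps onto $\tilde Z(e+1)\otimes\cO_u/\mathfrak m_u^2$ for every closed point $u\in U$. So the value and the first derivatives of $\varphi$ at $u$ can be prescribed freely. The conditions that $\varphi (u)$ have rank at most $\rho -2$, respectively at most $\rho -3$, have codimension $2$, respectively at least $6$. If the rank is exactly $\rho -2$, then near $u$ the minors generate an ideal with two generators, whose differentials are the components of the induced map
$$
T_uU\ra\operatorname{Hom}(\ker\varphi (u),\operatorname{coker}\varphi (u)).
$$
The target has dimension two, so failure of surjectivity is a further condition of codimension $n-2$. The total, $n$, exceeds $\dim U$. Counting dimensions in the three corresponding incidence varieties proves the claim.

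We obtain an exact sequence
\begin{equation}\label{EB}
0\ra R(-e-1)^{\rho -1}\ra Z\ra Q\ra 0,
\end{equation}
in which $Q$ has rank one and is free at primes of height at most one. At a prime $\ip$ of height $h$,
\begin{equation}\label{Epd}
\pd Q_\ip\leq\max\{h-3,1\}.
\end{equation}
This is less than $h$ when $h\geq 2$, so $Q$ is torsion-free. Therefore $Q(-c)\cong P$ for some integer $c$ and some homogeneous ideal $P$ whose elements have no common factor. We have $P\neq R$, because $Z$ is not free. For $\ip\supset P$, inequality (\ref{Epd}) gives
$$
\dept (R/P)_\ip\geq\min\{2,h-2\}.
$$
So $P$ is unmixed of height two and $R/P$ satisfies $(S_2)$. By the Hilbert-Burch theorem, $\tilde P$ is generated on $U$ by the maximal minors of $\varphi$. The singular locus of $R/P$ thus has codimension at least $4$ in $\operatorname{Spec}R$, and $R/P$ satisfies $(R_1)$. Hence $R/P$ is normal. Being graded with $k$ in degree zero, it is a domain.

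For a suitable choice of $\rho$ coordinates of $F_2$, the map $z\mapsto\det (z,\varphi_1,\ldots ,\varphi_{\rho -1})$ is a non-zero homogeneous map $Q\ra R$. Its image is $fP$ for some form $f$. The basis of $F_2$ lies in non-negative degrees, so for a minimal generator $z$ of $Z$ all entries of this determinant have degree at most $e+1$. This proves (ii).

Finally, $\reg (Z)>e+1$ and (\ref{EB}) give $\reg (Q)\geq\reg (Z)$. Since $Q$ has a non-zero element of degree at most $e$ and $P$ is proper, $c\geq 1-e$. This proves (iii).
\end{proof}

\begin{Theorem}\label{Normal}
Let $r\geq 3$, $t\geq 2$ and $n=4r$. There is a homogeneous prime ideal $P\subset R$ of height two, generated in degrees at most $32^nt^3$, such that $R/P$ is normal and
$$
\reg (P)\geq t^{2^{r-1}}-n.
$$
\end{Theorem}

\begin{proof}
Take the module $N$ of Theorem \ref{Module} with $g=3$. As $t^{2^{r-1}}-1>3r$, Proposition \ref{Bourbaki} applies with $e=3r$, and gives the stated lower bound. The degrees of the generators are at most
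$$
(3r+1)\,16^r\,4^r\,(2tr\,7^r)^3\leq 32r^4\cdot 21952^r\,t^3\leq 2^{20r}t^3,
$$
where we used $32r^4\leq 32^r$ for $r\geq 3$ and $21952<2^{15}$.
\end{proof}

Eisenbud and Goto \cite{EG} conjectured that the ideal of a non-degenerate projective variety $X$ over an algebraically closed field has regularity $\reg (X)\leq\deg (X)-\operatorname{codim}(X)+1$.

\begin{Corollary}\label{EGfails}
Let $k$ be algebraically closed and let $r\geq 4$. There are a constant $\gamma >0$ and non-degenerate projectively normal varieties $X\subset\PP^{4r-1}$ of codimension two, of arbitrarily large regularity, with
$$
\reg (X)\geq\gamma\deg (X)^{2^{r-2}/3}.
$$
In particular the Eisenbud-Goto inequality fails for projectively normal varieties in $\PP^{15}$.
\end{Corollary}

\begin{proof}
The prime $P$ of Theorem \ref{Normal} contains a regular sequence of two forms of degree $32^nt^3$, so $\deg (R/P)\leq 32^{2n}t^6$. Let $t$ grow. If $P$ contained a linear form, it would be a complete intersection with $\reg (P)=\deg (R/P)$. This is impossible for $t\gg 0$, because $2^{r-1}>6$.
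\end{proof}

\section{A lower bound for the regularity of prime ideals}\label{D}

Theorem \ref{Normal} already contradicts the conjecture of Bayer and Mumford: as $t$ grows, it forces the exponent of $d$ to be at least $2^{n/4}/6$. It says nothing, however, when $d$ is small compared with $n$. The following result covers all degrees beyond a constant.

\begin{Theorem}\label{Main}
There are absolute constants $d_0$, $n_0$ and $c>0$ with the following property. For every infinite field $k$ and all $d\geq d_0$, $n\geq n_0$, there is a homogeneous prime ideal $P\subset k[x_1,\ldots ,x_n]$, generated in degrees at most $d$, such that
$$
\reg (P)\geq d^{2^{cn}}.
$$
\end{Theorem}

For the proof we replace the module of Section \ref{B}, which has many generators, by a cyclic module with few relations. The sum map $\sigma$, which involves all the factors at once, is replaced by difference maps along the edges of a tree. Until the proof of Theorem \ref{Main}, the field $k$ is arbitrary. We keep the notation $E$, $g$, $A$, $\Theta$, and we fix $r\geq 2$.

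Let $V$ be a set of $2r+1$ vertices $c_0,\ldots ,c_r,l_1,\ldots ,l_r$, taken in this order, with weights
$$
a_{c_0}=-163,\quad a_{c_1}=-7,\quad a_{c_i}=-9\ \ (1<i<r),\quad a_{c_r}=-5,\quad a_{l_i}=10.
$$
We call the $c_i$ negative and the $l_i$ positive. For $1\leq i\leq r$, join $c_{i-1}$ to $c_i$ by an edge $e$ of multiplicity $m_e=2$, and join $c_i$ to $l_i$ by an edge $e$ of multiplicity $m_e=1$.

For $J\subset V$, let $\iota (J)$ be the number of negative vertices in $J$. For an edge $e=\{v,w\}\subset J$ and $1\leq s\leq g$, let $\Delta_{e,s}\subset A^J$ be the divisor on which the factors $v$ and $w$ have the same $s$-th coordinate. As the graph is a tree, these divisors have simple normal crossings. Set
$$
D_J:=\sum_{e\subset J}\sum_{s=1}^gm_e\Delta_{e,s}.
$$

Cover $E$ by two affine open sets, and let $\cI$ be the $g$-th external power of the corresponding \v Cech resolution of $\cO_E$. Then $\cF\mapsto\Gamma (A^J,\cF\otimes\cI^{\boxtimes J})$ is an exact functor that computes cohomology on $A^J$. For $v\in V$ and $m\geq 1$ define a complex of sheaves on $A$ by
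$$
\cJ_{v,m}:=\begin{cases}
\Theta^{10m}\otimes\cI &\text{if $v$ is positive,}\\
\Theta^{a_v}\otimes\cI [g]&\text{if $v$ is negative and $m=1$,}\\
0&\text{if $v$ is negative and $m>1$.}
\end{cases}
$$
The complex $\Gamma (A,\cJ_{v,m})$ has homology only in degree zero. For $m=1$ this homology has dimension $n_v:=|a_v|^g$. Choose $n_v$ cycles that represent a basis. If $v$ is positive, they are just sections of $\Theta^{10}$. Let $R_v$ be a polynomial ring with one variable for each of these cycles, and let $R:=\bigotimes_vR_v$, graded by $\NN^V$.

For $\mu\in\NN^V$ with support $J$, set
$$
C_\mu :=\Gamma\big( A^J,\ \cO (D_J)\otimes\boxtimes_{v\in J}\cJ_{v,\mu_v}\big) ,\qquad C:=\bigoplus_\mu C_\mu .
$$
For $\mu =0$ this is $k$. A variable of $R_v$ acts on $C_\mu$ as follows. If $\mu_v=0$, it inserts the corresponding cycle as a new external factor, and then applies the inclusion $\cO (D_J)\subset\cO (D_{J\cup\{v\}})$ of sheaves on $A^{J\cup\{v\}}$. If $\mu_v>0$ and $v$ is positive, it multiplies by the corresponding section. If $\mu_v>0$ and $v$ is negative, it acts by zero. The inserted cycles have homological degree zero, so these operators are commuting maps of complexes. Hence $C$ is a bounded complex of $\NN^V$-graded $R$-modules.

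\begin{Lemma}\label{Hom}
(i) $H_j(C)=0$ unless $j$ is a non-negative multiple of $g$.

(ii) There is $\mu\in\NN^V$ with $\mu_{l_r}=2^{2^{r-1}}$ such that $H_0(C)_\mu\neq 0$ and $H_0(C)_{\mu +se_{l_r}}=0$ for $s\gg 0$.
\end{Lemma}

\begin{proof}
(i) Let $\mu$ have support $J$. We may assume that $\mu_v=1$ for all negative $v\in J$. Then $C_\mu$ computes, with a shift by $[g\iota (J)]$, the cohomology of the line bundle attached in Lemma \ref{Index} to
$$
H_\mu =\sum_{v\in J}a_v\mu_vz_v^2+\sum_{e=\{v,w\}\subset J}m_e(z_v-z_w)^2.
$$
A vertex $l_i\in J$ with $c_i\notin J$ splits off a non-zero diagonal entry. Modulo $2$, the rest of the matrix is a direct sum of blocks $(1)$, for $c_i\in J$ without a positive neighbor in $J$, and $\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$, for $\{c_i,l_i\}\subset J$. So $\det H_\mu\neq 0$. The form is positive definite on the span of the positive vertices, so $\ind H_\mu\leq\iota (J)$. By Lemma \ref{Index}, $C_\mu$ has non-zero homology exactly in degree $g(\iota (J)-\ind H_\mu )$.

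(ii) Take $\mu_{c_i}=1$ for all $i$, and set $w_i:=1/(10\mu_{l_i}+1)$. Completing the square in $z_{l_i}$ replaces the terms that contain it by $(1-w_i)z_{c_i}^2$. This is also correct when $\mu_{l_i}=0$, in which case there are no such terms. Hence $H_0(C)_\mu\neq 0$ if and only if the remaining form in $z_{c_0},\ldots ,z_{c_r}$ is negative definite. The opposite of that form has a tridiagonal matrix, with $2$ next to the diagonal and with diagonal
$$
161,\quad 2+w_1,\quad 4+w_2,\quad\ldots ,\quad 4+w_{r-1},\quad 2+w_r.
$$
It is positive definite if and only if its pivots $p_0,\ldots ,p_r$ are positive, where $p_0=161$ and $p_i$ is the $i$-th diagonal entry minus $4/p_{i-1}$. Set $\eta_1:=4/161$ and $\eta_{i+1}:=4/p_i-2$ for $1\leq i<r$. Then
$$
p_i=2-(\eta_i-w_i),\quad\eta_{i+1}=\frac{2(\eta_i-w_i)}{2-(\eta_i-w_i)}\quad (1\leq i<r),\qquad p_r=w_r-\eta_r.
$$
Using Lemma \ref{Greedy}, choose $\mu_{l_1},\ldots ,\mu_{l_{r-1}}$ in turn so that $0<\eta_i-w_i<10\eta_i^2$. By induction $p_i>1$ and $0<20\eta_{i+1}<(20\eta_i)^2$. As $20\eta_1<1/2$, we get $1/\eta_r>20\cdot 2^{2^{r-1}}$. With these choices, $H_0(C)_\mu\neq 0$ if and only if $10\mu_{l_r}+1<1/\eta_r$, and (ii) follows.
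\end{proof}

Lemma \ref{Trunc} bounds the shifts in each block separately, which would give a total degree proportional to $r$. The point of the next lemma is that at most $4j$ blocks are involved in homological degree $j$.

\begin{Lemma}\label{Kos}
Set $b:=163^g+1$. Then

(i) $H_0(x;C)$ is a copy of $k$ in degree zero,

(ii) $H_j(x;C)$ vanishes in total degrees greater than $4bj$,

(iii) $\dim_kH_1(x;C)\leq\gamma r$, where $\gamma$ depends only on $g$.
\end{Lemma}

\begin{proof}
We filter $C$ by the order of the poles. Let $y=(y_{e,s})$ run over the families of integers with $0\leq y_{e,s}\leq m_e$, ordered by a total order $\preceq$ that refines the componentwise order. Replacing $D_J$ by $\sum_{e\subset J}\sum_sy_{e,s}\Delta_{e,s}$ in the definition of $C$ gives a subcomplex of $R$-modules $C^y$. Set
$$
G^y:=\sum_{y'\preceq y}C^{y'}\Big/\sum_{y'\prec y}C^{y'}.
$$
In each degree, the dimension of $H_j(x;C)$ is at most the sum of those of the $H_j(x;G^y)$.

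Let $V(y)$ be the union of the edges $e$ such that $y_{e,s}>0$ for some $s$. Let $Z_y\subset A^{V(y)}$ be the intersection of the $\Delta_{e,s}$ with $y_{e,s}>0$. Consider a degree $\mu$ with support $J$. If $V(y)\not\subset J$, then $G^y_\mu =0$, because $y$ can be decreased without changing $C^y_\mu$. If $V(y)\subset J$, the normal crossings show that the corresponding subquotient of $\cO (D_J)$ is the restriction of $\cO (\sum y_{e,s}\Delta_{e,s})$ to $Z_y\times A^{J\setminus V(y)}$. This restriction is trivial, since $\Delta_{e,s}$ is a fiber of a map to $E$. Therefore
\begin{equation}\label{Egr}
G^y\cong K^y\otimes_k\bigotimes_{v\notin V(y)}T^v,
\end{equation}
where
$$
K^y:=\bigoplus_{\operatorname{supp}\mu =V(y)}\Gamma\big( A^{V(y)},\ \cO_{Z_y}\otimes\boxtimes_{v\in V(y)}\cJ_{v,\mu_v}\big) ,\qquad
T^v:=k\oplus\bigoplus_{m\geq 1}\Gamma (A,\cJ_{v,m}).
$$
Here $K^y$ is a complex over $\bigotimes_{v\in V(y)}R_v$, with $K^0=k$, and $T^v$ is a complex over $R_v$. The Koszul homology of $G^y$ is the tensor product of the Koszul homologies of the factors in (\ref{Egr}), each taken with respect to its own variables. We need three facts about them.

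(a) The complex $T^v$ has homology only in degree zero, and this homology is a cyclic $R_v$-module generated in degree zero. This is clear for negative $v$. For positive $v$ the homology is $\bigoplus_mH^0(E,\cO_E(10m\,o))^{\otimes g}$, and an elliptic normal curve is projectively normal. In particular $H_0(x;T^v)=k$.

(b) The Koszul homology of $K^y$ has degree at most $b$ in each block, and its total dimension is bounded in terms of $g$ and $|V(y)|$. Indeed, over the positive blocks $K^y$ is, up to a homological shift, a complex as in Lemma \ref{Trunc} with all degrees raised by one. So the degree in such a block is at most $n_v$. The negative blocks act by zero and contribute exterior algebras, so the degree in such a block is at most $n_v+1$. The dimension is bounded by Lemma \ref{Trunc}(2), because the sheaves that occur there are external products of line bundles of bounded degree on copies of $E$. The same bounds hold for $T^v$, which is an extension of $k$ by a complex of the same kind.

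(c) We have $H_j(x;K^y)=0$ for $j<|V(y)|/4$. If $H_1(x;K^y)\neq 0$, then $V(y)$ is connected. By (\ref{ESS}) it suffices to prove the corresponding vanishing for the homology of $K^y$. For each $s$, consider the graph on $V(y)$ formed by the edges with $y_{e,s}>0$. The variety $Z_y$ is a product of copies of $E$, one for each pair $(s,L)$ with $L$ a connected component of the $s$-th graph. The line bundle in degree $\mu$ is an external product, with degree $\sum_{v\in L}a_v\mu_v$ on the factor $(s,L)$. So the homology of $K^y_\mu$ lies in degrees of the form
$$
\sum_{(s,L)}\big(\iota (L)-h_{s,L}\big) ,
$$
where $h_{s,L}\in\{0,1\}$ is a degree in which that factor has cohomology. If $|L|=1$, the summand is zero. If $|L|\geq 2$, then $|L|\leq 2\iota (L)$, and there are two cases. When $\iota (L)=1$, we have $L=\{c_i,l_i\}$ with $i\geq 1$. The line bundle then has degree at least $10-9>0$, and the summand is $1$. When $\iota (L)\geq 2$, the summand is at least $\iota (L)-1\geq\iota (L)/2$. In both cases it is at least $\max\{1,|L|/4\}$. Every vertex of $V(y)$ lies in some $L$ with $|L|\geq 2$, so the sum is at least $|V(y)|/4$. If the sum is $1$, then there is only one such pair $(s,L)$, and $V(y)=L$. This proves (c).

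Statement (i) follows from (a) and (c), since only $y=0$ contributes in homological degree zero, and the part of $C$ of degree $\mu =0$ is $k$.

A non-zero summand of $H_j(x;G^y)$ has the form $H_{j'}(x;K^y)\otimes\bigotimes_vH_{j_v}(x;T^v)$ with $j'+\sum j_v=j$. By (a) and (c), its degree is non-zero in at most $4j'+(j-j')\leq 4j$ blocks. Now (b) gives (ii).

For $j=1$, the contribution of $y=0$ is $\bigoplus_vH_1(x;T^v)$. Any other contribution is $H_1(x;K^y)$, where $V(y)$ is connected and has at most four vertices. Each vertex of the tree has at most three neighbors, so the number of such $y$ is at most $r$ times a constant depending on $g$. Hence (b) gives (iii).
\end{proof}

\begin{Theorem}\label{Ideal}
For every $g\geq 1$ there is a constant $\gamma_g$ with the following property. For every field $k$ and every $r\geq 2$, there is a homogeneous ideal $I$, with at most $\gamma_gr$ generators, in a polynomial ring $R$ over $k$ with at most $\gamma_gr$ variables, such that
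$$
t_j(R/I)\leq 4j(163^g+1)\ \text{ for }j\leq g,\qquad\reg (R/I)\geq 2^{2^{r-1}}.
$$
\end{Theorem}

\begin{proof}
The ring $R$ above has at most $163^g(2r+1)$ variables. By Lemma \ref{Hom}(i), Lemma \ref{Gap} applies to $C$. Together with Lemma \ref{Kos}, it shows that $H_0(C)\cong R/I$ for an ideal $I$ with the required number of generators and the required bounds on $t_j$. The bound on the regularity follows from Lemma \ref{Hom}(ii) and Lemma \ref{Lower}.
\end{proof}

The following lemma is due to McCullough and Peeva, who prove much more precise statements in \cite[Theorem 1.6]{MP}. We recall the argument for the part we use.

\begin{Lemma}\label{Rees}
Let $I$ be a proper non-zero homogeneous ideal with $m$ minimal generators in a polynomial ring $S$ with $n$ variables. There is a homogeneous prime ideal $P$ in a standard graded polynomial ring with $n+2m+2$ variables such that

(i) $P$ is generated in degrees at most $\max\{2t_1(S/I)+2,\ t_2(S/I)+1\}$,

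(ii) $\reg (P)\geq t_j(S/I)-j$ for all $j\geq 2$.
\end{Lemma}

\begin{proof}
Let $f_1,\ldots ,f_m$ be minimal generators of $I$, of degrees $\delta_i$, and let $\tau$ be a variable of degree one. Present the domain $D:=S[I\tau ,\tau^2]$ as a quotient of $S[y_1,\ldots ,y_m,z]$ by $y_i\mapsto f_i\tau$ and $z\mapsto\tau^2$, where $\deg y_i=\delta_i+1$ and $\deg z=2$. Its graded Betti numbers are those of $D/zD=S\oplus I\tau$ over $S[y]$. The latter ring is defined by the products $y_iy_j$ and by the forms $\sum h_iy_i$ with $\sum h_if_i=0$. This gives the bound in (i) for the ideal of $D$. The part of $y$-degree one of the minimal resolution of $D/zD$ is a free $S$-resolution of $I(-1)$. In steps $j\geq 1$, its basis is part of the basis of that minimal resolution. Hence $t_j(D)\geq t_{j+1}(S/I)+1$ for $j\geq 1$, which gives the bound in (ii).

Now substitute $y_i\mapsto y_i'u_i^{\delta_i}$ and $z\mapsto z'u_0$, where the new variables have degree one. This is a flat graded map to a standard graded polynomial ring, so it preserves graded Betti numbers. Each single substitution replaces a domain $D$ by a ring $D':=D[y',u]/(y'u^\delta -h)$ with $0\neq h\in D$ and $\delta\geq 1$. The element $u$ is a non-zerodivisor on $D'$, and $D'[u^{-1}]=D[u,u^{-1}]$. So $D'$ is a domain containing $D$, and the final ideal is prime.
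\end{proof}

\begin{Theorem}\label{Bounded}
There are absolute constants $d_0$, $n_1$ and $c_1>0$ such that, for every field $k$ and every $n\geq n_1$, there is a homogeneous prime ideal $P\subset k[x_1,\ldots ,x_n]$ generated in degrees at most $d_0$ with
$$
\reg (P)\geq 2^{2^{c_1n}}.
$$
\end{Theorem}

\begin{proof}
Apply Lemma \ref{Rees} to the ideal of Theorem \ref{Ideal} with $g=2$. The resulting prime lies in at most $3\gamma_2r+2$ variables and is generated in degrees at most $d_0:=8(163^2+1)+2$. For large $r$ the regularity of $R/I$ is attained at a step $j\geq 3$, so $\reg (P)\geq 2^{2^{r-1}}$. Take the largest $r$ with $3\gamma_2r+2\leq n$, and adjoin the missing variables.
\end{proof}

The main result now follows by combining the two constructions.

\begin{proof}[Proof of Theorem \ref{Main}]
Let $d_0$ be as in Theorem \ref{Bounded}, and let $n$ be large. If $d_0\leq d\leq 2^{100n}$, the prime of that theorem satisfies
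$$
\reg (P)\geq 2^{2^{c_1n}}\geq d^{\,2^{c_1n}/(100n)}.
$$
If $d>2^{100n}$, set $r:=\lfloor n/4\rfloor$ and $t:=\lceil d^{1/4}\rceil$. Then $32^nt^3\leq 8\cdot 32^nd^{3/4}\leq d$. After adjoining at most three variables, the prime of Theorem \ref{Normal} is generated in degrees at most $d$ and satisfies
$$
\reg (P)\geq d^{2^{r-3}}-n\geq d^{2^{r-4}}.
$$
So any positive $c<\min\{c_1,1/4\}$ works, with a suitable $n_0$.
\end{proof}

We end with two further consequences. Over an algebraically closed field, the regularity of a non-degenerate prime ideal is bounded by a function of its degree alone \cite{CCMPV}. Part (ii) shows that such a function must be at least doubly exponential in a power of the degree, even for projectively normal varieties.

\begin{Corollary}\label{Last}
There is an absolute constant $c>0$ such that:

(i) Over any field and for all large $n$, there is a homogeneous prime ideal $P$ in $n$ variables, generated by quadrics, with $\reg (P)\geq 2^{2^{n^c}}$.

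(ii) Over any algebraically closed field, there are projectively normal varieties $X$ of codimension two, of arbitrarily large regularity, with $\reg (X)\geq 2^{2^{\deg (X)^c}}$.
\end{Corollary}

\begin{proof}
(i) Let $P\subset R$ be the prime of Theorem \ref{Bounded} in $m$ variables. The Veronese ring $B:=(R/P)^{(d_0)}$ is the quotient of the quadratic algebra $R^{(d_0)}$ by linear forms. So it is a domain defined by quadrics in at most $m^{d_0}$ variables. By \cite{AE}, the regularity of a module over a Koszul algebra is at most its regularity over a polynomial ring presenting that algebra. Hence the $i$-th term of the minimal free resolution of $B$ over the Koszul algebra $R^{(d_0)}$ is generated in degrees at most $\reg (B)+i$. Sheafifying on $\PP^{m-1}$ gives an exact sequence $\cdots\ra\cF_2\ra\cF_1\ra\tilde P\ra 0$ with $\reg (\cF_i)\leq d_0(\reg (B)+i)$. As $P$ is saturated, it follows that $\reg (P)\leq d_0(\reg (B)+m)$. Take $m=\lfloor n^{1/d_0}\rfloor$ and adjoin the missing variables.

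(ii) Take $N=R/I$ from Theorem \ref{Ideal} with $g=3$ and $r$ large, and set $e:=12(163^3+1)$. By the Koszul complex, $\beta_3(N)\leq\binom{n}{3}\binom{n+e}{e}$, where $n\leq\gamma_3r$. Proposition \ref{Bourbaki} gives a projectively normal variety of codimension two whose degree is at most $((e+1)\beta_3(N))^2$, hence bounded by a fixed polynomial in $r$, and whose regularity is at least $2^{2^{r-1}}-e$.
\end{proof}

\begin{Remark}
We made no attempt to optimize the constants. The primes of Theorem \ref{Bounded} are not claimed to be normal, and we do not know whether normal examples exist with generators of bounded degree. Nothing here bears on the Eisenbud-Goto inequality for smooth varieties.
\end{Remark}

\end{document}
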